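\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On the Dynamics of the Kicked Rotor,\\ Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove dynamical localization for the quantum kicked rotor
$e^{-2\pi i\alpha(D+k)^2}e^{-iV}$ with an analytic kick $V$ of any size.
For each $k$ and all $\alpha$ outside a set of Hausdorff dimension zero, the
spectrum is pure point, the eigenvectors decay exponentially in momentum, and
the energy stays bounded. For every Diophantine $\alpha$ the energy grows at
most like a power of $\log t$.
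\end{abstract}

\section{Introduction}

Let $V:\bR\to\bR$ be $2\pi$-periodic and analytic, and fix $\rho>0$ with
\[
\sum_{n\in\bZ}|\widehat V(n)|e^{2\rho|n|}<\infty,\qquad
\widehat V(n):=\frac1{2\pi}\int_0^{2\pi}e^{-in\theta}V(\theta)\,d\theta .
\]
With $D=-i\partial_\theta$ and $\alpha,k\in\bR$, the kicked rotor is the
unitary operator
\[
U:=e^{-2\pi i\alpha(D+k)^2}\,e^{-iV}\qquad\text{on }L^2(\bR/2\pi\bZ).
\]
It is the evolution over one period for the Hamiltonian
$2\pi\alpha(D+k)^2+V\sum_j\delta(t-j)$. The standard model has
$V=\kappa\cos\theta$ and $k=0$.

Write $\|\cdot\|_{H^s}$ for the Sobolev norms. We call $U$ \emph{localized}
if the following two properties hold:
\begin{itemize}
\item there are $\gamma>0$ and an orthonormal basis of eigenvectors
$\varphi_j$ of $U$ with $|\widehat\varphi_j(n)|\le C_je^{-\gamma|n|}$;
\item $\sup_{t\in\bZ}\|U^t\psi\|_{H^s}\le C_s\|\psi\|_{H^s}$ for all $s>0$
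and $\psi\in H^s$.
\end{itemize}
For $s=1$ the second property says that the kinetic energy is bounded in
time. The number $\alpha$ is \emph{Diophantine} if
$\dist(q\alpha,\bZ)\ge cq^{-\nu}$ for some $c,\nu>0$ and all integers
$q\ge1$. No smallness of $V$ is assumed in what follows.

\begin{theorem}\label{loc}
\begin{itemize}
\item[(i)] For every $k$, the operator $U$ is localized for all $\alpha$
outside a set of Hausdorff dimension zero.
\item[(ii)] For every Diophantine $\alpha$, it is localized for all $k$
outside a set of Hausdorff dimension zero.
\item[(iii)] For every Diophantine $\alpha$ there is a $b$ such that for all
$k$ and all $s>0$
\[
\|U^t\psi\|_{H^s}\le C_s\big(\log(2+|t|)\big)^{bs}\,\|\psi\|_{H^s}
\qquad(t\in\bZ).
\]
\end{itemize}
\end{theorem}

We derive this from a resolvent estimate, Theorem \ref{main}. That estimate
rests in turn on a dynamical fact, Theorem \ref{acc}: on average over $k$,
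no part of a state is uniformly accelerated.

The parameter $k$ may be read as the flux through a ring. It is also the
Bloch parameter of a particle on the line kicked by a periodic potential,
which is the setting of the experiments \cite{moore}.

Casati, Chirikov, Izrailev and Ford \cite{ccif} found numerically that the
quantum rotor stops absorbing energy although the classical one diffuses.
Fishman, Grempel and Prange \cite{fgp} related this to Anderson localization.
Since then localization has been expected for every $\kappa$ and typical
$\alpha$; see \cite{bell} for the mathematical background. Some $\alpha$
have to be excluded: rational values give resonances \cite{is}, and
continuous spectrum also occurs at irrational values \cite{cg}. The strongest
earlier result known to us is Bourgain's \cite{bour}, which builds on
\cite{bgs}. It gives localization for \emph{small} $\kappa$ and parameters
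outside a set of small measure. Results at all couplings exist for nearest
neighbour analogues, whose $2\times2$ transfer matrices have an explicit
Lyapunov exponent \cite{krue,cw}. The kick $e^{-iV}$ has infinite range, and
no such formula is available for it. Our proof covers all couplings, but it
gives no value for $\gamma$.

The proof has some resemblance to the work of Asch, Bentosela, Duclos and Nenciu
\cite{abdn} on crystal electrons in an electric field (see \cite{fl} for later
results on that model). They use that in the Bloch representation the levels
$(n+k)^2$ are swept at a speed proportional to the momentum. Levels with
distant momenta then meet only in short windows, and outside these windows a
resolvent bound applies. They determine how much of a state is accelerated
and read off the spectral properties from the answer. In their problem the
field does the sweeping; here we sweep the parameter itself. The ordering of
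the speeds enters twice. It confines the crossings (Lemma \ref{cross}), and it
rules out acceleration (Lemma \ref{sum}). The second use is the main new step.

Several ideas come from the following sources. Lemma \ref{sum} applies Herman's
subharmonicity argument \cite{herm} to a determinant of the propagator.
Estimating numerator and denominator in Cramer's rule and then removing double
resonances is the scheme of \cite{jito,bg}. For the numerator we use the
weights of \cite{ct} and unique ergodicity as in \cite{furm}; this step takes
the place of Kotani's theorem \cite{kota}. For the denominator we use
equidistribution of eigenvalues, as in \cite{jk}.

Section 2 states Theorem \ref{main} and deduces Theorem \ref{loc}. Section 3
reduces Theorem \ref{main} to the absence of acceleration and then proves the
latter.

\section{Spectral properties}

We identify $L^2(\bR/2\pi\bZ)$ with $\ell^2(\bZ)$. Thus $D\delta_n=n\delta_n$,
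and $V$ is convolution with $\widehat V$. We write
$Y(m,n)=\langle\delta_m,Y\delta_n\rangle$ and $e(s)=e^{-2\pi is}$. Indicator
functions are denoted by $\chi$, and $C,c$ are positive constants whose values
vary.

Let $\Lambda\subset\bZ$ be an interval with $|\Lambda|=L$ points, and let
$V_\Lambda$ be the compression of $V$ to $\ell^2(\Lambda)$. Put
\[
K:=e^{-iV},\qquad K_\Lambda:=e^{-iV_\Lambda},\qquad
U_\Lambda:=e(\alpha(D+k)^2)K_\Lambda .
\]
The matrix $U_\Lambda$ is unitary. With
$d_\Lambda(n):=\dist(n,\bZ\setminus\Lambda)$ we have
\begin{equation}\label{bdry}
|K(m,n)|\le Ce^{-\rho|m-n|},\qquad
\|(K-K_\Lambda)\delta_n\|\le Ce^{-\rho d_\Lambda(n)}\quad(n\in\Lambda).
\end{equation}
Indeed, $(V^j-V_\Lambda^j)\delta_n$ is a sum over the paths of $j$ steps which
start at $n$ and leave $\Lambda$. Its $\ell^1$ norm is therefore at most
$e^{-\rho d_\Lambda(n)}(\sum_p|\widehat V(p)|e^{\rho|p|})^j$. Summing the
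exponential series gives the second bound, and the first is obtained in the
same way.

Define the set of nonresonant quasienergies by
\[
\Sigma_\Lambda:=\{z:\ |z|=1,\ \dist(z,\sigma(U_\Lambda))\ge r_L\},\qquad
r_L:=e^{-(\log L)^2}.
\]
Our main estimate is the following.

\begin{theorem}\label{main}
Let $\alpha$ be Diophantine. There are $\varepsilon\in(0,\rho]$, an integer
$b$ and an $L_0$, depending only on $\alpha$ and $V$, such that for all $k$
and all $L\ge L_0$:
\begin{itemize}
\item[(i)] if $|\Lambda|=L$, $z\in\Sigma_\Lambda$ and $m,n\in\Lambda$, then
\[
|(U_\Lambda-z)^{-1}(m,n)|\le e^{-\varepsilon|m-n|+\varepsilon L/10};
\]
\item[(ii)] if $|z|=1$, every interval of $L^b$ points contains an interval
$\Lambda$ of $L$ points with $\dist(z,\sigma(U_\Lambda))\ge1/L$.
\end{itemize}
\end{theorem}

\begin{remark}
By (i), every long interval of momenta is a tunnelling barrier, except at
quasienergies very near one of its own levels. By (ii), no quasienergy is
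resonant with all the intervals in a long stretch.
\end{remark}

Two lemmas lead from here to Theorem \ref{loc}. The first treats the
nonresonant quasienergies.

\begin{lemma}\label{off}
In the setting of Theorem \ref{main}, if $d_\Lambda(n)\ge L/4$ then
\[
\|\chi_{\Sigma_\Lambda}(U)\delta_n\|\le Ce^{-\varepsilon L/10}.
\]
\end{lemma}

\noindent{\bf Proof.}
For $m\in\Lambda$ put $g_m(z):=(U_\Lambda-z)^{-1}(m,n)$ on $\Sigma_\Lambda$ and
$g_m(z):=0$ elsewhere. For $p\in\Lambda$,
\[
\sum_{m\in\Lambda}U_\Lambda(p,m)g_m(z)-zg_p(z)
=\chi_{\Sigma_\Lambda}(z)\,\delta_{pn}.
\]
Substitute $U$ for $z$, apply both sides to $\delta_p$ and sum over $p$. This
gives
\[
\chi_{\Sigma_\Lambda}(U)\delta_n=\sum_{m\in\Lambda}g_m(U)(U_\Lambda-U)\delta_m .
\]
Now $|m-n|+d_\Lambda(m)\ge L/4$. By Theorem \ref{main}(i) and (\ref{bdry}),
the norm of the sum is at most $CLe^{\varepsilon L/10-\varepsilon L/4}$.
\hfill$\Box$

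\medskip
The second lemma treats the crossings. For $n\in\bZ$ put
\[
N:=\lfloor|n|/4\rfloor,\quad L:=2N+1,\quad
\Lambda_n:=[-N,N],\quad\Lambda_n':=[n-N,n+N].
\]

\begin{lemma}\label{cross}
Fix $k$ and let $u=\alpha$ vary, or fix $\alpha\ne0$ and let $u=k$ vary. For
every $u$ outside a set of Hausdorff dimension zero,
\begin{equation}\label{sep}
\dist\big(\sigma(U_{\Lambda_n}),\sigma(U_{\Lambda_n'})\big)\ge2r_L
\quad\text{for all sufficiently large }|n|.
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
It suffices to let $u$ range over a compact interval. An analytic family of
unitary matrices has analytic eigenvalues and normalized eigenvectors
\cite[Ch.~II]{kato}. Write the eigenvalues as $e(\lambda_i(u))$ for $\Lambda_n$
and $e(\mu_j(u))$ for $\Lambda'_n$. The derivative of each phase is the
expectation of $\partial_u[\alpha(D+k)^2]$ in the corresponding eigenvector.
This operator is $(D+k)^2$ in the first case and $2\alpha(D+k)$ in the second.

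On $\Lambda_n$ we have $|D|\le N$. On $\Lambda'_n$ the sign of $D$ is constant
and $3N\le|D|\le5N+3$. Hence in both cases, for large $|n|$,
\[
1\le|\partial_u(\mu_j-\lambda_i)|\le CN^2 .
\]
For each pair $(i,j)$ the set where $|e(\lambda_i)-e(\mu_j)|<2r_L$ is thus
covered by $CN^2$ intervals of length $Cr_L$. There are $L^2$ pairs, and
$\sum_nN^4r_L^d<\infty$ for every $d>0$. So the set of $u$ that are covered
for infinitely many $n$ has zero $d$-dimensional Hausdorff measure for every
$d>0$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{loc}.}
We use that for $s>0$
\begin{equation}\label{sob}
\|\psi\|_{H^s}^2\asymp\|\psi\|^2+\sum_{R=1,2,4,\dots}R^{2s}\,
\|\chi(|D|\ge R)\psi\|^2 .
\end{equation}

\noindent{\it ad (i) and (ii):}
The numbers which are not Diophantine form a set of Hausdorff dimension zero.
By Lemma \ref{cross} it is enough to prove localization when $\alpha$ is
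Diophantine and (\ref{sep}) holds.

For large $|n|$ the sets $\Sigma_{\Lambda_n}$ and $\Sigma_{\Lambda'_n}$ then
cover the unit circle. So for every Borel function $f$ with $|f|\le1$,
\[
|f(U)(n,m)|\le\|\chi_{\Sigma_{\Lambda_n}}(U)\delta_m\|
+\|\chi_{\Sigma_{\Lambda'_n}}(U)\delta_n\|.
\]
If $|m|\le|n|/10$, Lemma \ref{off} applies to both terms. With
$\gamma=\varepsilon/20$, and with $C$ enlarged to cover the remaining $n$,
\begin{equation}\label{ker}
|f(U)(n,m)|\le Ce^{-\gamma|n|}\qquad(|m|\le|n|/10).
\end{equation}
Take $f(z)=z^t$. Estimating the Hilbert--Schmidt norm of the block
$|n|\ge16R$, $|m|<R$, we get
\[
\|\chi(|D|\ge16R)U^t\psi\|\le\|\chi(|D|\ge R)\psi\|+Ce^{-\gamma R}\|\psi\|.
\]
By (\ref{sob}) the operators $U^t$ are uniformly bounded on $H^s$.

In particular the orbit of each $\delta_m$ is precompact, so $U$ has pure
point spectrum \cite{ev}. The vectors $\chi_{\{z\}}(U)\delta_m$, $m\in\bZ$,
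span a dense subspace of the eigenspace of $z$, and by (\ref{ker}) each of
them is $O(e^{-\gamma|n|})$. The Gram--Schmidt procedure gives the required
basis.

\medskip
\noindent{\it ad (iii):}
Let $R$ be a large integer and $L=\lfloor R^{1/b}\rfloor$. Choose smooth real
functions $\phi_j$ on the unit circle, at most $CL$ in number, with
$\sum_j\phi_j^2=1$ and $\|\phi_j''\|_\infty\le CL^2$, each supported in an arc
of length $1/(2L)$. Their Fourier coefficients satisfy
$\sum_q(1+|q|)|\widehat\phi_j(q)|\le CL^2$.

Fix $j$. By Theorem \ref{main}(ii) there is an interval
$\Lambda\subset[R,2R-1]$ of $L$ points with
$\operatorname{supp}\phi_j\subset\Sigma_\Lambda$. Let $Q$ be the projection
onto the sites to the right of its midpoint. The entry $[Q,U](m,n)$ vanishes
unless the midpoint separates $m$ and $n$. So (\ref{bdry}) and Lemma \ref{off}
give
\[
\|\phi_j(U)[Q,U]\|+\|[Q,U]\phi_j(U)\|\le Ce^{-cL}.
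\]
The commutator $[Q,U^q]$ is a sum of $|q|$ terms $\pm U^p[Q,U]U^{p'}$. With
$g(z)=z^t\phi_j(z)$, it follows that
\[
[Q,U^t\phi_j(U)^2]=[Q,g(U)]\phi_j(U)+g(U)[Q,\phi_j(U)]
\]
has norm at most $C(1+|t|)L^2e^{-cL}$. For any operator $Y$,
\[
\chi(D\ge2R)\,Y\,\chi(D<R)=\chi(D\ge2R)\,[Q,Y]\,\chi(D<R).
\]
We sum over $j$ and treat negative momenta in the same way. The result is
\[
\|\chi(|D|\ge2R)U^t\chi(|D|<R)\|\le C(1+|t|)e^{-cR^{1/b}}.
\]
In (\ref{sob}), use this bound for $R\ge(C\log(2+|t|))^b$ and unitarity for
smaller $R$. This proves (iii). \hfill$\Box$

\section{Dynamics}

Fix $\alpha$. We treat all Bloch parameters and quasienergies together. For
$\omega=(x,y)\in\bT^2=\bR^2/\bZ^2$ put
\[
U_\omega:=e(\alpha D^2+yD+x)K,\qquad
U_{\omega,\Lambda}:=e(\alpha D^2+yD+x)K_\Lambda .
\]
For $|z|=1$ the operator $z^{-1}U$ of Section 2 equals $U_\omega$ with
$y=2\alpha k$ and $e(x)=z^{-1}e(\alpha k^2)$. From now on $U$ stands for the
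family $(U_\omega)$, and $\omega$ is often omitted.

A family $Y=(Y_\omega)$ is \emph{covariant} if
\[
Y_\omega(m+1,n+1)=Y_{S\omega}(m,n),\qquad S(x,y):=(x+y+\alpha,\ y+2\alpha).
\]
The family $U$ is covariant, and so is every convolution operator. The skew
shift $S$ preserves Lebesgue measure, and
\[
S^n(x,y)=(x+ny+n^2\alpha,\ y+2n\alpha).
\]
For irrational $\alpha$ it is uniquely ergodic, so that Birkhoff averages of
continuous functions converge uniformly. The essentially bounded measurable
covariant families form a von Neumann algebra $\cM$, with the faithful normal
tracial state and the norm
\[
\tau(Y):=\int Y_\omega(0,0)\,d\omega,\qquad
\|Y\|_2^2:=\tau(Y^*Y)=\int\|Y_\omega\delta_n\|^2d\omega\quad(n\in\bZ).
\]

A kick changes the momentum by the force: $U^*DU=D-V'$. The mean acceleration
over $t$ periods is therefore the selfadjoint element
\begin{equation}\label{At}
A_t:=\frac1t\big(U^{-t}DU^t-D\big)=-\frac1t\sum_{s=0}^{t-1}U^{-s}V'U^s
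\end{equation}
of $\cM$, and $\|A_t\|\le\|V'\|_\infty$.

\begin{theorem}\label{acc}
For every real $\alpha$,
\[
\|A_t\|_2^2=\frac1{t^2}\int\|DU_\omega^t\delta_0\|^2\,d\omega\longrightarrow0
\qquad(t\to\infty).
\]
\end{theorem}

We first show that this implies Theorem \ref{main}.

\subsection{Proof of Theorem \ref{main}}

For $|\varepsilon|\le\rho$ put
\[
B:=e^{\varepsilon D}Ue^{-\varepsilon D},\qquad
B_\Lambda:=e^{\varepsilon D}U_\Lambda e^{-\varepsilon D}.
\]
These are obtained from $U$ and $U_\Lambda$ on replacing $\widehat V(n)$ by
$e^{\varepsilon n}\widehat V(n)$. So $B\in\cM$, and the $B_\Lambda$ are
uniformly bounded.

The proof of (\ref{bdry}) applies to $B$ and to $B^*$. Summing over
$n\in\Lambda$, we see that $B-B_\Lambda$ and $B^*-B_\Lambda^*$ have trace norm
at most $C$ as maps from $\ell^2(\Lambda)$ to $\ell^2(\bZ)$. Let $w$ be a
product of factors $B$ and $B^*$, and let $w_\Lambda$ be the same product of
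$B_\Lambda$ and $B_\Lambda^*$. Replacing one factor at a time gives
\begin{equation}\label{word}
\Big|\tr w_{\omega,\Lambda}-\sum_{n\in\Lambda}w_{S^n\omega}(0,0)\Big|\le C_w ,
\end{equation}
uniformly in $\omega$ and $\Lambda$. For $w=U^t$ the factors are unitary, and
one may take $C_w=Ct$.

We need the following theorem of Brown \cite{brown}; see also
\cite[Section~2]{hs}. To each $Y\in\cM$ belongs a compactly supported
probability measure $\mu_Y$ on $\mathbb C$ such that
\begin{equation}\label{brown}
\tau(\log|Y-z|)=\int\log|\lambda-z|\,d\mu_Y(\lambda)\qquad(z\in\mathbb C).
\end{equation}
The measure $\mu_{Y^t}$ is the image of $\mu_Y$ under
$\lambda\mapsto\lambda^t$, and Weyl's inequality holds in the form
\begin{equation}\label{weyl}
\int\log^+|\lambda|\,d\mu_Y(\lambda)\le\tau(\log^+|Y|).
\end{equation}

We begin with the numerator in Cramer's rule. The weight $e^{\varepsilon D}$
gains $\varepsilon$ per site, and Theorem \ref{acc} shows that it costs only
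$o(\varepsilon)$.

\begin{lemma}\label{num}
Let $\alpha$ be irrational. There is an $\varepsilon\in(0,\rho]$ such that for
all large $L$, all $\omega$, and all $\Lambda$ with $|\Lambda|=L$ and
$1\notin\sigma(U_{\omega,\Lambda})$,
\[
|\det(1-U_{\omega,\Lambda})|\;|(1-U_{\omega,\Lambda})^{-1}(m,n)|
\le e^{-\varepsilon|m-n|+\varepsilon L/20}.
\]
\end{lemma}

\noindent{\bf Proof.}
Multiplying $B$ by a number of modulus one amounts to a translation of $x$.
Hence $\tau(\log|B-z|)$ is constant on $|z|=1$. The mean of $\log|\lambda-z|$
over this circle is $\log^+|\lambda|$. So (\ref{brown}) and (\ref{weyl}) give,
for every $t\ge1$,
\[
\tau(\log|1-B|)=\int\log^+|\lambda|\,d\mu_B
=\frac1t\int\log^+|\lambda|\,d\mu_{B^t}\le\frac1t\,\tau(\log^+|B^t|).
\]
The operator $B$ is norm analytic in $\varepsilon$ near $0$, uniformly in
$\omega$, and $[D,U^t]=tU^tA_t$. Thus
\[
B^t=U^t(1+\varepsilon tA_t)+O_t(\varepsilon^2),\qquad
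|B^t|^2=1+2\varepsilon tA_t+O_t(\varepsilon^2).
\]
Since $\log^+s\le\frac12|s^2-1|$ and $\tau(|Y|)\le\|Y\|_2$, we obtain
\[
\tau(\log|1-B|)\le|\varepsilon|\,\|A_t\|_2+C_t\varepsilon^2 .
\]

By Theorem \ref{acc} we can fix $t$ with $\|A_t\|_2<1/50$. Next fix
$\varepsilon>0$ so small that the right side is less than $\varepsilon/40$.
In the rest of the proof $B$ is either of the two families belonging to
$\pm\varepsilon$. By monotone convergence there is an $\eta>0$ with
\[
\tfrac12\,\tau\big(\log(|1-B|^2+\eta^2)\big)<\varepsilon/30 .
\]
The functions $\omega\mapsto w_\omega(0,0)$ in (\ref{word}) are continuous,
because $B_\omega$ and $B_\omega^*$ are strongly continuous in $\omega$. By
unique ergodicity, $L^{-1}\tr w_{\omega,\Lambda}\to\tau(w)$ as $L\to\infty$,
uniformly in $\omega$ and $\Lambda$. Approximate $s\mapsto\log(s+\eta^2)$
uniformly by polynomials on an interval $[0,C]$ that contains the spectra of
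$|1-B|^2$ and of all $|1-B_\Lambda|^2$. We conclude that for large $L$ and
\emph{all} $\omega$,
\[
\eta^{-1}\det\big(|1-B_\Lambda|^2+\eta^2\big)^{1/2}\le e^{\varepsilon L/20}.
\]

Let $s_1\le\dots\le s_L$ be the singular values of $1-B_\Lambda$. Then
\[
|\det(1-B_\Lambda)|\,\|(1-B_\Lambda)^{-1}\|=\prod_{j\ge2}s_j
\le\eta^{-1}\prod_{j\ge1}(s_j^2+\eta^2)^{1/2}\le e^{\varepsilon L/20}.
\]
Finally, $\det(1-B_\Lambda)=\det(1-U_\Lambda)$ and
\[
(1-B_\Lambda)^{-1}(m,n)=e^{\pm\varepsilon(m-n)}(1-U_\Lambda)^{-1}(m,n).
\]
Choosing the sign of $m-n$ proves the lemma. \hfill$\Box$

\medskip
For the denominator we need a Weyl sum. Van der Corput's inequality
\cite[Ch.~1]{kn} and the Diophantine condition give, for any interval $I$ of
$R$ integers, any $\theta\in\bR$ and all integers $t\ge1$, $1\le H\le R$,
\begin{align}
\Big|\sum_{n\in I}e(t\alpha n^2+\theta n)\Big|^2
&\le\frac{2R}H\Big(R+\sum_{h=1}^H\frac1{\dist(2th\alpha,\bZ)}\Big)\nonumber\\
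&\le\frac{2R^2}H+CR\,(tH)^\nu .\label{vdc}
\end{align}

\begin{lemma}\label{den}
Let $\alpha$ be Diophantine and $L=|\Lambda|$ large. If
$\dist(1,\sigma(U_{\omega,\Lambda}))\ge r_L$, then
\[
\log|\det(1-U_{\omega,\Lambda})|\ge-CL/\log L,
\]
with $C$ independent of $\omega$ and $\Lambda$.
\end{lemma}

\noindent{\bf Proof.}
Write $U_\omega^t(0,0)=e(tx)g_t(y)$. By (\ref{At}),
$\|DU^s\delta_0\|\le s\|V'\|_\infty$. Replacing $y$ by $y'$ in one factor of
$U^t$ at a time, we get
\[
|g_t(y')-g_t(y)|\le2\pi|y'-y|\sum_{s=1}^t\|DU^s\delta_0\|\le Ct^2|y'-y|.
\]
Also $|g_t|\le1$. So the Fourier coefficients of $g_t$ have $\ell^1$ norm at
most $Ct^2$. Inserting the Fourier series into (\ref{word}) gives
\[
|\tr U_\Lambda^t|\le Ct+Ct^2\sup_\theta
\Big|\sum_{n\in\Lambda}e(t\alpha n^2+\theta n)\Big|.
\]
Put $\ell=\log L$. For $1\le t\le\ell^3$, the bound (\ref{vdc}) with
$H=\lfloor\ell^{18}\rfloor$ yields $|\tr U_\Lambda^t|\le Ct^2L\ell^{-9}$.

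Let $e(\lambda_1),\dots,e(\lambda_L)$ be the eigenvalues of $U_\Lambda$. By
the Erd\H os--Tur\'an inequality \cite[Ch.~2]{kn}, the discrepancy $\Delta$ of
the $\lambda_j$ modulo one satisfies
\[
\Delta\le C\ell^{-3}+C\sum_{1\le t\le\ell^3}\frac{|\tr U_\Lambda^t|}{tL}
\le C\ell^{-3}.
\]
The function $\phi(\lambda):=\max(\log|1-e(\lambda)|,-\ell^2)$ on $[0,1]$ has
nonnegative integral and variation at most $C\ell^2$. By the hypothesis and
Koksma's inequality \cite[Ch.~2]{kn},
\[
\log|\det(1-U_\Lambda)|=\sum_j\phi(\lambda_j)
\ge L\int_0^1\phi-L\Delta\operatorname{Var}\phi\ge-CL/\ell .
\]
\hfill$\Box$

\medskip
We now prove the two parts of Theorem \ref{main}.

\medskip
\noindent{\it ad (i):}
Choose $\omega$ corresponding to $k$ and $z$, and divide the bound of Lemma
\ref{num} by that of Lemma \ref{den}. For large $L$ we have
$CL/\log L\le\varepsilon L/20$, and (i) follows.

\medskip
\noindent{\it ad (ii):}
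The function $d(\omega):=\dist(1,\sigma(U_{\omega,[1,L]}))$ is the least
singular value of $1-U_{\omega,[1,L]}$. It is therefore Lipschitz with
constant $CL$. A translation of $x$ rotates the $L$ eigenvalues rigidly, so
$\max d\ge2\sin(\pi/2L)\ge2/L$. Hence $d\ge1/L$ on some square of area
$cL^{-4}$. By covariance it suffices to show that every orbit segment of $S$
of length $R=L^b-L$ meets this square.

Take an integer $b>35\nu+31$. Let $(p,q)\ne(0,0)$ be integers with
$|p|,|q|\le L^5$. The mean of $e(px+qy)$ over the segment is $O(L^{-15})$. For
$p\ne0$ this follows from (\ref{vdc}) with $H=L^{30}$, and for $p=0$ from
summing a geometric series. By the Erd\H os--Tur\'an--Koksma inequality
\cite[Ch.~2]{kn}, the segment has discrepancy at most
$C(L^{-5}+L^{10}L^{-15})$. For large $L$ this is less than the area of the
square. \hfill$\Box$

\subsection{Proof of Theorem \ref{acc}}

Let $P:=\chi(D\le0)$ and $P^\perp:=1-P$. The operator
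\[
T_t:=PU^{-t}P^\perp U^tP,\qquad 0\le T_t\le1,
\]
gives the probability of passing from nonpositive to positive momentum in $t$
periods.

The idea is to occupy all levels $n\le0$ by independent fermions. Then
$\det(1-T_t)$ is the probability of finding the same configuration at time
$t$. Every other configuration has a larger total momentum, so its phase
turns faster when $y$ is swept. For this reason the average over $y$ of
$\log\det(1-T_t)$ cannot decrease faster than linearly in $t$. Uniform
acceleration, on the other hand, would carry a number of states proportional to
$t$ across the origin, each with probability close to one. That would force a
faster decrease. We now make both statements precise.

\begin{lemma}\label{sum}
There is a finite constant $C_V$ such that for all $t\ge1$
\[
\sum_{j=1}^\infty\frac1j\int\tr\,(T_t)^j\,d\omega\le C_V\,t .
\]
\end{lemma}

\noindent{\bf Proof.}
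We first work in $\Lambda=[-N,N]$ and define $T_{t,\Lambda}$ with $U_\Lambda$
in place of $U$. Fix $x$ and write
\[
U_\Lambda=\zeta^DW,\qquad\zeta:=e(y),\qquad W:=e(\alpha D^2+x)K_\Lambda .
\]
For subsets $I,J\subset\Lambda$ with $N+1$ elements, let $Y[I,J]$ be the
corresponding minor of a matrix $Y$, and put $p(I):=\sum_{n\in I}n$. The set
$I_0:=[-N,0]$ is the unique minimizer of $p$. By the Cauchy--Binet formula,
with $I_t:=I_0$,
\[
U_\Lambda^t[I_0,I_0]=\sum_{I_1,\dots,I_{t-1}}\ \prod_{s=0}^{t-1}
\zeta^{p(I_s)}\,W[I_s,I_{s+1}].
\]
The right side is $\zeta^{tp(I_0)}$ times a polynomial in $\zeta$ whose
constant term is $W[I_0,I_0]^t$. Jensen's inequality gives
\[
\int_0^1\log\big|U_\Lambda^t[I_0,I_0]\big|\,dy
\ge t\log\big|W[I_0,I_0]\big|=t\log\big|K_\Lambda[I_0,I_0]\big|.
\]
By unitarity, $|U_\Lambda^t[I_0,I_0]|^2=\det(1-T_{t,\Lambda})$. Expanding the
logarithm and integrating over $x$, we obtain
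\begin{equation}\label{fin}
\sum_{j=1}^\infty\frac1j\int\tr\,(T_{t,\Lambda})^j\,d\omega
\le-t\log\det(1-T_{1,\Lambda}).
\end{equation}
Here $T_{1,\Lambda}=PK_\Lambda^*P^\perp K_\Lambda P$ does not depend on
$\omega$.

Now let $N\to\infty$. We extend $V_\Lambda$ by zero, and hence $K_\Lambda$ by
the identity and $T_{t,\Lambda}$ by zero. Then $e^{-isV_\Lambda}\to e^{-isV}$
strongly for all real $s$, so $T_{t,\Lambda}\to T_t$ strongly. The diagonal
entries of $(T_{t,\Lambda})^j$ are nonnegative. By Fatou's lemma, the sum in
the statement is at most the lower limit of the left side of (\ref{fin}).

For the right side, note that $[P,V]$ is Hilbert--Schmidt, with squared norm
$\sum|n||\widehat V(n)|^2$, and that $[P,V_\Lambda]$ is its compression to
$\Lambda$. The formula
\[
[P,K_\Lambda]=-i\int_0^1e^{-isV_\Lambda}[P,V_\Lambda]e^{-i(1-s)V_\Lambda}\,ds
\]
shows that $P^\perp K_\Lambda P\to P^\perp KP$ in Hilbert--Schmidt norm. Hence
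$T_{1,\Lambda}\to T_1$ in trace norm. The lemma follows with
$C_V=-\log\det(1-T_1)$, provided that $1$ is not an eigenvalue of $T_1$.

Suppose $T_1f=f$. Then $f=Pf$ and $PKf=0$. Split $V=V_-+V_+$ into its Fourier
modes with $n\le0$ and with $n>0$; both parts are bounded functions. In the
identity
\[
e^{-iV_-}f=e^{iV_+}Kf
\]
the left side has only modes $n\le0$ and the right side only modes $n>0$. So
both sides vanish, and $f=0$. \hfill$\Box$

\medskip
It remains to show that acceleration contradicts Lemma \ref{sum}. The map
$Y\mapsto U^*YU$ is an isometry for $\|\cdot\|_2$. By (\ref{At}) and von
Neumann's mean ergodic theorem, $A_t$ is a Cauchy sequence in this norm. The
$A_t$ are uniformly bounded. So along a subsequence, to which we restrict $t$
from now on, they converge strongly for almost every $\omega$. The limit $A$
is a selfadjoint element of $\cM$, and it is also the limit of the full
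sequence in $\|\cdot\|_2$. We must prove that $A=0$.

Suppose not. We have $\tau(A)=-\tau(V')=0$, and $\tau$ is faithful. So there is
a $v>0$ for which the projection $\Pi:=\chi(A\ge2v)\in\cM$ satisfies
$\tau(\Pi)>0$.

For almost every $\omega$, the selfadjoint operators
$t^{-1}U^{-t}DU^t=A_t+D/t$ converge to $A$ on the finitely supported vectors,
which are a common core. They therefore converge in the strong resolvent
sense, and bounded continuous functions of them converge strongly
\cite[Theorems VIII.25 and VIII.20]{rs}. Take a continuous $h$ with
$0\le h\le1$, equal to $1$ on $(-\infty,v]$ and to $0$ on $[2v,\infty)$. Then
\[
\|\chi(D\le vt)U^t\Pi\delta_0\|\le\|h(A_t+D/t)\Pi\delta_0\|
\longrightarrow\|h(A)\Pi\delta_0\|=0 .
\]
By dominated convergence,
\[
\xi_t:=\int\Big(2\|\chi(D>vt/2)\Pi\delta_0\|
+\|\chi(D\le vt)U^t\Pi\delta_0\|\Big)d\omega\longrightarrow0 .
\]

Consider the vectors $f_n:=\Pi\delta_n$ for the integers $n$ with
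$-vt\le n\le-vt/2$. Since $T_t$ is the product of the three projections $P$,
$U^{-t}P^\perp U^t$ and $P$,
\[
\|T_tf_n-f_n\|\le2\|P^\perp f_n\|+\|PU^tf_n\|.
\]
Shift the site $n$ to the origin by covariance. The integral of the right side
over $\omega$ is then seen to be at most $\xi_t$. As $\|T_t\|\le1$ and
$\|f_n\|\le1$, this gives
\[
\int\langle f_n,(T_t)^jf_n\rangle\,d\omega\ge\tau(\Pi)-j\xi_t .
\]
Moreover
$\tr\,(T_t)^j\ge\tr\,\Pi(T_t)^j\Pi\ge\sum_n\langle f_n,(T_t)^jf_n\rangle$, and
the sum has $vt/2+O(1)$ terms. Hence for every fixed $j$,
\[
\liminf_{t\to\infty}\frac1t\int\tr\,(T_t)^j\,d\omega\ge\frac v2\,\tau(\Pi).
\]
Lemma \ref{sum} now gives
\[
\frac v2\,\tau(\Pi)\sum_{j=1}^J\frac1j\le C_V\qquad\text{for every }J,
\]
which is impossible. So $A=0$. This proves Theorem \ref{acc}, and with it
Theorems \ref{main} and \ref{loc}. \hfill$\Box$

\end{document}
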